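# Bramson's law and convergence to critical fronts for KPP equations in periodic media of any dimension with localized inhomogeneity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study KPP equations with random, nonlocal or discrete dispersal, in a space-time periodic medium of any dimension with a localized inhomogeneity. For initial data supported near an arbitrary convex set, we prove that far from this set the solution converges to critical pulsating fronts. We give a geometric formula for the logarithmic delay. For compactly supported data we identify the limiting phase in every direction. For front-like data in dimension $N\ge2$, the inhomogeneity does not even change the phase. The proof combines moment identities, a local limit theorem and a reflection.

## 1. Introduction

Kong and Shen [KS1, KS2] showed that a localized inhomogeneity does not change the spreading speeds of a KPP equation. Like the Freidlin–Gärtner formula [GF, W], this locates the invasion up to an error $o(t)$. The finer questions are where the front is and what shape it has. Bramson [B] answered them on the homogeneous line. Beyond that case, the best results I know are the following.

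* **Homogeneous diffusion in $\mathbb R^N$.** For compactly supported data, Gärtner [Gä] found the delay $\frac{N+2}2\log t$. Ducrot [D] treated asymptotically homogeneous media. Roquejoffre, Rossi and Roussier-Michon [RRR] proved convergence of the phase.
* **Unbounded supports.** For the homogeneous equation, Hamel and Rossi [HR1] proved that solutions with convex initial support become locally planar. In [HR2] they bounded the lag for general supports and asked for sharper estimates.
* **Periodic media, $N=1$.** Hamel, Nolen, Roquejoffre and Ryzhik [HNRR] proved convergence up to a bounded shift. Lubetzky, Thornett and Zeitouni [LTZ] identified the shift for branching Brownian motion.
* **Periodic media, $N\ge2$.** Shabani [S] located the level sets along each ray up to $O(1)$, for $u_t=\Delta u+\mu(x)F(u)$ and compactly supported data.
* **Other dispersal.** In homogeneous media the delay is known on $\mathbb Z$ [BFRZ], along the axes of $\mathbb Z^N$ [H], and for nonlocal dispersal ([Gr] for $N=1$; see [HW] for work of Roquejoffre and Zhang when $N\ge2$). On periodic lattices, Hu and Wang [HW] proved an upper bound in all directions and left the matching lower bound open.

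To my knowledge, convergence to pulsating fronts with an identified phase was open in general periodic media of dimension $N\ge2$, for each kind of dispersal. The sharp delay for general convex supports appears to be new even for $u_t=\Delta u+u-u^2$.

### 1.1 Setting

Let $\mathcal H=\mathbb R^N$ or $\mathbb Z^N$, with Lebesgue or counting measure. Fix a lattice $\Lambda\subset\mathcal H$ of rank $N$. *Periodic* means $\Lambda$-periodic in $x$ and $1$-periodic in $t$. We consider
$$u_t=\mathcal Du+uf(t,x,u),\qquad u(0,\cdot)=u_0,\tag{1}$$
where $\mathcal D$ is one of the following operators.

* **(R)** $\mathcal Du=\nabla\cdot(\mathbf A\nabla u)+\mathbf B\cdot\nabla u$, with $\mathbf A,\mathbf B$ smooth and periodic, and $\mathbf A$ symmetric positive definite.
* **(N)** $\mathcal Du=\int\kappa(y-x)(u(y)-u(x))\,dy$, with $0\le\kappa\in C_c(\mathbb R^N)$ and $\kappa(0)>0$.
* **(L)** $\mathcal Du=\sum_{|e|=1}a_e(t,x)(u(x+e)-u(x))$ on $\mathbb Z^N$, with $a_e>0$ continuous and periodic.

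We make three assumptions.

**(H1)** There is a periodic $C^2$ function $f^0(t,x,u)$, nonincreasing in $u\ge0$, and there are $M>0$ and $\nu\in(0,\frac12]$, such that $f,f^0<0$ for $u\ge M$. For $0\le u\le M$, the function $f$ is Lipschitz and
$$|f-f^0|\le C(1+|x|)^{-1-\nu}.$$
We call (1) with $f=f^0$ the *periodic equation*, and put $a=f^0(\cdot,\cdot,0)$.

**(H2)** For each $p\in\mathbb R^N$, the equation $u_t=\mathcal Du+au$ has a solution $e^{-p\cdot x+k(p)t}\phi_p(t,x)$ with $\phi_p$ positive, continuous and periodic. Moreover, $\inf k>0$.

Existence of $\phi_p$ is automatic in (R) and (L), by the Krein–Rutman theorem. In (N) it holds if $a$ is independent of $x$, and under the conditions of [KS1, Proposition 3.5]. The condition $\inf k>0$ says that the spreading speed is positive in every direction. For symmetric autonomous problems it reduces to $k(0)>0$.

**(H3)** The periodic equation has a positive periodic solution $u^+$ that attracts, uniformly in $x$, every solution with positive constant initial value.

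This is automatic under Kong and Shen's assumption $\partial_uf^0<0$. Indeed, $\varepsilon\phi_0$ is a subsolution for small $\varepsilon$, so such a solution $u$ stays between two positive constants. Then $(1+Ce^{-\gamma t})u$ is a supersolution for small $\gamma$. Thus any two solutions with data between positive constants approach each other exponentially. Apply this to $u(t)$ and $u(t+1)$ to obtain $u^+$.

By Lemma 2.1, $k$ is analytic and superlinear, and $D^2k>0$. Write
$$v=\nabla k(p),\qquad\Gamma=D^2k(p),\qquad\sigma^2=p\cdot\Gamma p,$$
$$\Sigma=\{p:\ k(p)=p\cdot\nabla k(p)\},\qquad \mathcal W=\{x:\ p\cdot x\le k(p)\ \text{for all }p\}.$$
The Wulff shape $\mathcal W$ is the set where the Legendre transform of $k$ is nonpositive. So it is a smooth strictly convex body with $0$ in its interior. The map $\nabla k$ is a diffeomorphism from $\Sigma$ to $\partial\mathcal W$, and $p$ is an outer normal at $\nabla k(p)$. For each unit vector $\xi$, exactly one positive multiple $p$ of $\xi$ lies in $\Sigma$. The spreading speed in direction $\xi$ is $k(p)/|p|=\min_{\mu>0}k(\mu\xi)/\mu$.

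**Proposition 1.1 (critical fronts).** *For each $p\in\Sigma$ there is a unique bounded function $U_p(\zeta;t,x)\ge0$ such that $U_p(p\cdot x-k(p)t-\vartheta;t,x)$ is an entire solution of the periodic equation for every $\vartheta\in\mathbb R$, and*
$$U_p(\zeta;t,x)=\phi_p(t,x)\,e^{-\zeta}\,(\zeta+O(1))\qquad(\zeta\ge0).\tag{2}$$
*It is positive, continuous and periodic in $(t,x)$. It tends to $u^+$ as $\zeta\to-\infty$, and*
$$U_p(\zeta;\cdot)\le U_p(\zeta-h;\cdot)\le e^hU_p(\zeta;\cdot)\qquad(h\ge0).\tag{3}$$
*The bounds and limits are uniform in $p,t,x$.*

These are pulsating fronts of minimal speed. For autonomous diffusion equations they are well known; see [HRq].

### 1.2 Results

Let $0\le u_0\le M$ be uniformly continuous. Assume that there are a closed convex set $K$, with $\emptyset\neq K\ne\mathbb R^N$, and $R_0\ge1$ such that
$$u_0(x)=0\ \text{ if }\operatorname{dist}(x,K)>R_0,\qquad\int_{B(y,R_0)}u_0\ge1/R_0\ \text{ for all }y\in K.\tag{4}$$
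Nonzero compactly supported data correspond to $K=\{0\}$. The front-like data of [KS1] correspond to half-spaces.

For $x\notin K$ let
$$T=T(x)=\min\{t\ge0:\ x\in K+t\mathcal W\}.$$
There are unique $y_0\in K$ and $p\in\Sigma$ with $x=y_0+T\nabla k(p)$. Separating $K$ from $x-T\mathcal W$ gives $p\cdot(y_0-y)\ge0$ for $y\in K$. Let $V=V(x)$ be the Lebesgue measure of the cap
$$\mathcal C(x)=\{y\in\mathbb R^N:\ \operatorname{dist}(y,K)\le1,\ \ p\cdot(y_0-y)\le1,\ \ |y-y_0|\le\sqrt T\}.$$

**Theorem 1.** *Assume (H1)–(H3) and (4). There is a function $\beta(x)$, defined where $T(x)\ge1$, with*
$$C^{-1}\,V\,T^{-\frac{N+2}2}\le\beta\le C\,V\,T^{-\frac{N+2}2},\tag{5}$$
*such that, for every $R$, as $\operatorname{dist}(x,K)\to\infty$,*
$$\sup_{t\ge0,\ |x'-x|\le R}\Big|u(t,x')-U_p\big(p\cdot(x'-y_0)-k(p)t-\log\beta(x);\,t,x'\big)\Big|\longrightarrow0 .$$

So a distant observer at $x$ sees one critical front, which arrives at time $t_*(x)+O(1)$, where
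$$t_*(x)=T+\frac1{k(p)}\Big(\frac{N+2}2\log T-\log V\Big).\tag{6}$$
Up to $O(1)$, the bracket is $\frac32\log T$ for a half-space, and $\frac{N+2-j}2\log T$ for a $j$-dimensional subspace. For the convex region bounded by a parabola in $\mathbb R^2$, one has $V\asymp\min(T^{1/2},(1+|y_0|)^{3/4})$. Every coefficient between $\frac32$ and $2$ then occurs in a single solution.

Let $e^{p\cdot x-k(p)t}\phi_p^*$ be the solution of the adjoint linearized equation with $\phi_p^*$ positive and periodic, normalized so that $\phi_p\phi_p^*$ has spatial mean $1$.

**Theorem 2.** *(a) Let $u_0\not\equiv0$ have compact support, and take $K=\{0\}$. For $p\in\Sigma$, the limit*
$$\alpha_p=\lim_{t\to\infty}\int u(t,x)\,(p\cdot x-k(p)t)\,e^{p\cdot x-k(p)t}\phi_p^*(t,x)\,dx$$
*exists. It is positive and Hölder continuous in $p$. Theorem 1 holds with*
$$\beta=\frac{2\alpha_p}{(2\pi)^{N/2}\,\sigma^2\sqrt{\det\Gamma}}\;T^{-\frac{N+2}2}.$$

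*(b) Let $K=\{x\cdot\xi\le0\}$ and $N\ge2$. Let $u^0$ solve the periodic equation with the same datum $u_0$. Then*
$$\sup_{t\ge0}|u(t,x)-u^0(t,x)|\to0\qquad\text{as }x\cdot\xi\to\infty .$$

*(c) Let $K=\{x\cdot\xi\le0\}$, and let $u_0$ be a uniformly continuous function of $x\cdot\xi$. Then Theorem 1 holds with $\beta=AT^{-3/2}$ for a constant $A>0$. The direction $\xi$ may be irrational.*

Monotonicity of $f^0$ is not needed for the position of the front.

**Corollary 3.** *Let $u_t=\mathcal Du+F(t,x,u)$, with $F$ periodic and $C^2$. Assume that $F=0$ at $u=0,1$, and that $0<F\le au$ for $0<u<1$, where $a=F_u(\cdot,\cdot,0)$ is $C^2$. Assume (H2), (4) and $u_0\le1$. For each $\varepsilon>0$ there is $C_\varepsilon$ such that, whenever $\operatorname{dist}(x,K)\ge C_\varepsilon$,*
$$u(t,x)\le\varepsilon\ \text{ for }t\le t_*(x)-C_\varepsilon,\qquad u(t,x)\ge1-\varepsilon\ \text{ for }t\ge t_*(x)+C_\varepsilon .$$

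In case (L) with $K=\{0\}$, this gives the lower bound left open in [H, HW].

Three limitations are inherent in the problem. Without convexity the solution need not become locally planar [HR1]. Slowly decaying inhomogeneities can change the delay [D]. For general front-like data, $T^{3/2}\beta$ need not converge [RR].

### 1.3 Method

After removing the critical exponential, the solution satisfies a conservative linear equation with absorption near a moving hyperplane. The first moment normal to this hyperplane is almost conserved. We subtract Duhamel's formula at a point and at its mirror image. The unknown absorption cancels to leading order, and a Gaussian dipole remains.

The first moment is the classical one of [B] and of the derivative martingale [LS]. Mass and moment balances give the upper bounds in [H, HW]. Treating the nonlinearity as a source is in the spirit of [BBD]. Matching with a front at an intermediate distance comes from [NRR]. Section 2 is standard Floquet–Bloch theory, which we include because we need uniformity in $p$ for all three dispersals.

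## 2. Linear theory

Constants $c,C>0$ may change from line to line. They are uniform for $p$ in compact sets.

We use the comparison principle for functions of at most exponential growth, and also on bounded space-time domains. In (N) and (L), the lateral boundary of a domain means the exterior points within the jump range. Comparison gives $0\le u\le M$.

We also use two elementary facts.

**(P) Positivity.** If $u\ge0$ and $u_t\ge\mathcal Du-Cu$, then $u(s+\tau,x)\ge c_R\int_{B(x,R)}u(s,\cdot)$, uniformly for $\tau$ in compact subsets of $(0,\infty)$.

**(D) Local dependence.** Suppose $D$ is bounded and $D_t=\mathcal DD+bD+e$ on $[s,s+\tau]$, with $|b|\le C$. Then, for every $y$,
$$\sup_{t,x}e^{-|x-y|}|D|\le C_\tau\sup_{t,x}e^{-|x-y|}\big(|D(s,x)|+|e(t,x)|\big).$$

Fact (P) follows from the Gaussian lower bound in (R), and from the Dyson series in (N) and (L). Fact (D) follows by comparison with $\exp(Ct+\sqrt{1+|x-y|^2})$.

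Fix $p$, write $\phi=\phi_p$ and $k=k(p)$, and put $z=p\cdot x-kt-z_0$ for any constant $z_0$. The substitution $u=\phi e^{-z}w$ turns $u_t=\mathcal Du+au$ into
$$w_t=\mathcal Gw,$$
where $\mathcal G$ is periodic and $\mathcal G1=0$. In (R), $\mathcal G$ is a diffusion operator. Otherwise $\mathcal Gw=\int J(t,x,y)(w(y)-w(x))\,dy$, with $J\ge0$ bounded, continuous and of finite range.

The solution operators $S(t,s)$, $t>s$, are given by probability measures of full support. In (N),
$$S(t,s)=E(t,s)+\int_s^tS(t,r)J(r)E(r,s)\,dr,\tag{7}$$
where $E(r,s)$ is multiplication by $E(r,s,y)=\exp(-\int_s^r\!\int J(r',y,y')\,dy'dr')\le e^{-c(r-s)}$.

**Lemma 2.1.** *The function $\phi_p^*$ exists. With suitable normalizations, $k$, $\phi_p$ and $\phi_p^*$ are analytic in $p$. Moreover, $D^2k>0$, and $k(p)/|p|\to\infty$ as $|p|\to\infty$.*

*Proof.* For $\theta\in\mathbb R^N$, consider the continuous functions with $g(x+n)=e^{i\theta\cdot n}g(x)$ for $n\in\Lambda$. On this space $S(1,0)$ is a contraction. It is compact in (R) and (L). In (N) it is a compact operator plus one of norm less than $1$, by (7).

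Suppose $S(1,0)g=\lambda g$ with $|\lambda|=1$ and $g\ne0$. Evaluate at a maximum point of $|g|$. Full support forces $g$ to be constant. This has two consequences:

* If $\theta$ is not in the dual lattice, the spectral radius is less than $1$.
* If $\theta=0$, then $1$ is a simple eigenvalue and the rest of the spectrum lies in a smaller disc. A Jordan block is excluded because $S(1,0)$ is a contraction.

The kernel of $S(1,0)$ decays faster than any exponential. So its conjugate by $e^{-(q-p)\cdot x}$, acting on periodic functions, is analytic in $q\in\mathbb C^N$. Perturbation theory gives the analyticity of $k$ and $\phi$. For complex $q$ near $p$, and for all real $q$, the function
$$e_q=e^{-(q-p)\cdot x+(k(q)-k(p))t}\,\phi_q/\phi_p\tag{8}$$
solves $w_t=\mathcal Gw$.

In (R) and (L), $\phi_p^*$ exists by the Krein–Rutman theorem. In (N), the spectral projection gives a periodic family of probability measures $\mu_s=\mu_tS(t,s)$ on the torus, with full support. Letting $t\to\infty$ in (7) shows that $\mu_s$ has the positive continuous density
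$$y\mapsto\int_s^\infty E(r,s,y)\int J(r,x,y)\,\mu_r(dx)\,dr,\tag{9}$$
where $\mu_r$ is extended periodically. Dividing by $\phi_p$ gives a multiple of $\phi_p^*$. The time-reversed adjoint equation is of the same type, so $\phi_p^*$ is analytic too.

Differentiate (8) once and twice at $q=p$ in a direction $e\ne0$. This gives solutions
$$Y=e\cdot(x-vt)+\text{periodic},\qquad Y^2+t\,e\cdot\Gamma e+\text{periodic}.$$
Hence $S(n,0)Y(0)^2-Y(n)^2=n\,e\cdot\Gamma e+O(1)$. The one-step variance $S(j+1,j)Y(j)^2-Y(j+1)^2$ is positive, continuous, periodic in $x$ and independent of $j$. By telescoping, the left side is at least $cn$. Thus $\Gamma>0$.

Finally, let $\eta\ge0$ be a nonzero compactly supported continuous function, and let $n\in\Lambda$. The solution of $u_t=\mathcal Du+au$ with datum $\eta$ exceeds $c_n\eta(\cdot-n)$ at time $1$, for some $c_n>0$. So it exceeds $c_n^j\eta(\cdot-jn)$ at time $j$. It is also at most $C_pe^{-p\cdot x+k(p)t}$. Therefore $k(p)\ge p\cdot n+\log c_n$ for all $p$ and $n$, which gives superlinearity. ∎

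Put $\rho=\phi_p\phi_p^*$. The integral $\int w\rho\,dx$ is conserved by $S$. Let
$$G_\tau(X)=(2\pi\tau)^{-N/2}(\det\Gamma)^{-1/2}\exp\big(-X\cdot\Gamma^{-1}X/2\tau\big).$$

**Lemma 2.2 (local limit theorem).** *There is a kernel $\Pi\ge0$ such that, for $\tau=t-s\ge2$ and bounded $g$,*
$$S(t,s)g(x)=\int\Pi(t,x;s,y)\,g(y)\rho(s,y)\,dy+O(e^{-c\tau}\|g\|_\infty),$$
$$|\Pi(t,x;s,y)-G_\tau(x-y-\tau v)|\le C\tau^{-\frac{N+1}2}.$$

*Proof.* First let $g$ be continuous with $|g(x)|\le e^{-|x-y|}$. Let $Q$ be a period cell and $Q^*$ the dual cell centred at $0$. Then
$$g(x)=\frac{|Q|}{(2\pi)^N}\int_{Q^*}g_\theta(x)\,d\theta,\qquad g_\theta(x)=\sum_{n\in\Lambda}g(x+n)e^{-i\theta\cdot n},$$
and $\|g_\theta\|_\infty\le C$. For small $|\theta|$, the spectral facts above give
$$S(t,s)g_\theta(x)=e^{i\theta\cdot(x-y)+\tau(k(p-i\theta)-k(p))}\Big(\frac1{|Q|}\int g\rho(s,\cdot)+O(|\theta|)\Big)+O(e^{-c\tau}).$$
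For the other $\theta\in Q^*$ the left side is $O(e^{-c\tau})$. These bounds are uniform, by compactness and norm continuity in $(p,\theta)$. Since
$$k(p-i\theta)-k(p)=-i\theta\cdot v-\tfrac12\theta\cdot\Gamma\theta+O(|\theta|^3),$$
integration in $\theta$ gives, for $\tau\ge1$,
$$S(t,s)g(x)=G_\tau(x-y-\tau v)\int g\rho(s,\cdot)+O(\tau^{-\frac{N+1}2}).\tag{10}$$

In (L), take $g=\mathbf 1_{\{y\}}$. In (R), apply (10) from time $s+1$ to the kernel of $S(s+1,s)$ with pole $y$. This kernel has a Gaussian bound, and its integral against $\rho(s+1,\cdot)$ is $\rho(s,y)$.

In (N), use (7) and apply (10) to $J(r,\cdot,y)$ for $r\le s+\tau/2$. Replacing $t-r$ by $\tau$ in the Gaussian costs $O((r-s)\tau^{-(N+1)/2})$, which is integrable against $E(r,s)$. Larger $r$ contribute $O(e^{-c\tau})$ to the kernel. By (9), the total weight is $\rho(s,y)$. ∎

### Test functions

From now on $p\in\Sigma$ unless stated otherwise. The strictly convex function $\lambda\mapsto k(\lambda p)$ is then tangent to $\lambda k(p)$ at $\lambda=1$. So
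$$\gamma(\lambda):=k(\lambda p)-\lambda k(p)=\tfrac12\sigma^2(\lambda-1)^2+O(|\lambda-1|^3),$$
and $\gamma(\lambda)>0$ for real $\lambda\ne1$. By (8) and differentiation at $\lambda=1$, the equation $w_t=\mathcal Gw$ has the solutions
$$e^{-(\lambda-1)z+\gamma(\lambda)t}\,\phi_{\lambda p}/\phi_p\qquad\text{and}\qquad z+\psi,\tag{11}$$
with $\psi$ periodic.

Suppose $w_t=\mathcal Gw+H$, where $w$ and $H$ decay exponentially in $x$. For test functions $Y$ of polynomial growth,
$$\frac d{dt}\int wY\rho=\int(w\,\mathcal AY+HY)\rho.\tag{12}$$
Here $\mathcal AY=Y_t+\rho^{-1}\big(\mathcal G^\dagger(\rho Y)-Y\mathcal G^\dagger\rho\big)$, and $\mathcal G^\dagger$ is the formal adjoint. The spatial part of $\mathcal A$ is again a diffusion or jump generator. Hence $\mathcal A\Theta(Y)\ge\Theta'(Y)\mathcal AY$ for smooth convex $\Theta$.

The adjoint exponential solutions show that $\mathcal A$ annihilates $e^{(\lambda-1)z-\gamma(\lambda)t}\phi^*_{\lambda p}/\phi_p^*$. Differentiate twice at $\lambda=1$, and also take $\lambda=\frac12$. We obtain periodic functions $\psi_1,\psi_2$ such that, with $Z=z+\psi_1$ and $E^*=e^{-z/2}\phi^*_{p/2}/\phi_p^*$,
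$$\mathcal A1=\mathcal AZ=0,\qquad\mathcal A(Z^2+\psi_2)=\sigma^2,\qquad\mathcal AE^*=\gamma(\tfrac12)E^*.\tag{13}$$

## 3. The dipole law

Put $\langle t\rangle=t+2$ and
$$\delta=\frac{\nu}{10(N+1)}.$$

**Proposition 3.1.** *Let $y\in\mathbb R^N$ and $d=|z(0,y)|$. Let $w\ge0$ solve*
$$w_t=\mathcal Gw-hw+bw+r\qquad(t>0),\tag{14}$$
*where*
$$0\le h\le C_0\min(1,e^{-z}),\qquad|b|\le C_0\langle t\rangle^{-1-\nu},\qquad0\le r\le C_0e^{-(t+|x-y|)/C_0},$$
$$w(0,x)\le C_0e^{-|x-y|},\qquad w\le C_0e^{z+d}.$$
*The following hold, with constants depending only on $C_0$, $\nu$ and the periodic medium.*

*(a) $w(t,x)\le C\exp\big(-c|x-y-vt|/\sqrt{\langle t\rangle}\big)$.*

*(b) There is a number $\alpha$ such that*
$$\Big|\int wz\rho\,dx-\alpha\Big|\le C(1+d)^C\langle t\rangle^{-\nu/2},\qquad c\int_{\{z(1,\cdot)\ge C\}}w(1,\cdot)\le\alpha\le C(1+d)^C .$$

*(c) If $t\ge C$, $d\le\log^3t$ and $z(t,x)\ge t^{1/2-\delta}$, then*
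$$w(t,x)=\frac{2\alpha\,z(t,x)}{\sigma^2t}\,G_t(x-y-vt)+O\big(t^{-\frac{N+1}2-3\delta}\big).$$

*Proof.* **Step 1: localization.** Since $h\ge0$ and $\|b(t)\|_\infty$ is integrable,
$$w(t)\le CS(t,s)w(s)+C\int_s^tS(t,s')r(s')\,ds'.\tag{15}$$
Take $s=0$ and compare with multiples of $e_{p+\eta}$, for small real $\eta$. This gives
$$w\le C\exp\big(-\eta\cdot(x-y-vt)+C|\eta|^2t\big).$$
Choose $\eta$ parallel to $x-y-vt$, of length $c\langle t\rangle^{-1/2}$. This proves (a).

Put $\ell=\ell(t)=1+d+\log^2\langle t\rangle$. In this proof, $A\lesssim B$ means $|A|\le C\ell^CB$. By (a), $w\le C_0e^{z+d}$ and $h\le C_0e^{-z}$, the following integrals are $\lesssim\langle t\rangle^{-n}$ for every $n$:

* the integral of $w$ over $\{|x-y-vt|>\ell\sqrt{\langle t\rangle}\}\cup\{z<-\ell\}$;
* the integral of $hw$ over $\{|z|>\ell\}$.

This remains true with weights polynomial in $x-y-vt$ and $z$.

**Step 2: moments.** Define
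$$m=\int w\rho,\quad D=\int hw\rho,\quad m_1=\int wZ\rho,\quad\bar m_1=\int w(1+|z|)\rho,\quad m_2=\int w(Z^2+\psi_2)\rho .$$
By (12), $m'=-D+O(\langle t\rangle^{-1-\nu}m+e^{-ct})$. Hence
$$m(t)+\int_s^tD\le C\big(m(s)+e^{-cs}\big)\qquad(t\ge s).\tag{16}$$
In particular, $m\le C$ and $\int_0^\infty D\le C$.

By Step 1, $\bar m_1\le m_1+C\ell^C$. By (12), (13) and Step 1,
$$|m_1'|\le C\ell D+C\langle t\rangle^{-1-\nu}\bar m_1+C\ell^C\langle t\rangle^{-2}.$$
Gronwall's inequality gives $\bar m_1\lesssim1$. Step 1 then gives $\int w(1+z^2)\rho\lesssim\langle t\rangle^{1/2}$. Using (12) and (13) again,
$$m_2'-\sigma^2m\lesssim D+\langle t\rangle^{-1/2-\nu}.$$
Integration yields $\int_0^tm\lesssim\langle t\rangle^{1/2}$. Average (16) over $s\in[t/2,t]$, and then apply it from time $t$. We obtain
$$m(t)+\int_t^\infty D\lesssim\langle t\rangle^{-1/2}.\tag{17}$$

Let $H=-hw+bw+r$. By Step 1, $\int|H|(1+|z|)\rho\lesssim D+\langle t\rangle^{-1-\nu}$. Summing (17) over dyadic intervals gives
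$$\int_t^\infty\!\!\int|H|(1+|z|)\rho\,dx\,ds\lesssim\langle t\rangle^{-\nu}.\tag{18}$$
Since $m_1'=\int HZ\rho$, the function $m_1$ has a limit $\alpha$. As $Z-z$ is bounded, (17) and (18) give
$$\int wz\rho-\alpha\lesssim\langle t\rangle^{-\nu}.\tag{19}$$
This proves (b), except for the lower bound.

**Step 3: positivity.** Let $\Theta$ be smooth and convex, with $\Theta(s)=0$ for $s\le0$ and $\Theta(s)=s-1$ for $s\ge2$. For a large constant $R$ put
$$F=Z-R+E^*,\qquad Y=\Theta(F)\,\mathbf 1_{\{z\ge0\}}.$$
We have $F<0$ on $\{0\le z\le R/2\}$. This band is wider than the jump range when $R$ is large. Where $Y>0$, we have $z>R/2$ and $0<F\le z$. There, for large $R$,
$$\mathcal AY\ge\Theta'(F)\,\gamma(\tfrac12)E^*\ge C_0e^{-z}F\,\Theta'(F)\ge hY .$$
Where $Y=0$, it attains its minimum, so $\mathcal AY\ge0$. By (12),
$$\frac d{dt}\int wY\rho\ge-C_0\langle t\rangle^{-1-\nu}\int wY\rho.$$
Also $|Y-z|\le C(1+\max(-z,0))$, so $\int wY\rho\to\alpha$ by Step 1 and (17). Thus $\alpha\ge c\int(wY\rho)(1,\cdot)$. Since $Y\ge1$ for large $z$, this completes (b).

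**Step 4: reflection.** Assume the hypotheses of (c), so that $\ell\le C\log^3t$. The map
$$\mathcal RX=X-2\sigma^{-2}(p\cdot X)\,\Gamma p$$
is an involution. It preserves every $G_\tau$ and changes the sign of $p\cdot X$.

Put $X=x-y-vt$. Choose $x'\in\mathcal H$ within distance $\sqrt N$ of $y+vt+\mathcal RX$. Since $p\cdot v=k$, we have $z(t,x')=-z(t,x)+O(1+d)$. So $w(t,x')\le C_0e^{z(t,x')+d}$ is smaller than any negative power of $t$. It therefore suffices to estimate $w(t,x)-w(t,x')$.

Put $s_0=t^{1/2}$ and $\tau_0=t^{1-3\delta}$. We use
$$w(t)=S(t,s_0)w(s_0)+\int_{s_0}^tS(t,s)H(s)\,ds .$$
For a source point $(s,\tilde x)$ write $\tau=t-s$ and $\tilde X=\tilde x-y-vs$. Then $p\cdot\tilde X=z(s,\tilde x)+O(d)$. Lemma 2.2 and $|\nabla G_\tau|\le C\tau^{-(N+1)/2}$ give
$$\Pi(t,x;s,\tilde x)-\Pi(t,x';s,\tilde x)=G_\tau(X-\tilde X)-G_\tau(X-\mathcal R\tilde X)+O(\tau^{-\frac{N+1}2}).\tag{20}$$
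In particular, this difference is $O\big((1+|p\cdot\tilde X|)\tau^{-(N+1)/2}\big)$. The exponential remainder in Lemma 2.2 is negligible for $\tau\ge\tau_0$.

*Sources with $s\le t-\tau_0$.* By (18) and (20), their contribution is
$$\lesssim\tau_0^{-\frac{N+1}2}s_0^{-\nu}=t^{-\frac{N+1}2-\frac{7\nu}{20}}\le t^{-\frac{N+1}2-7\delta}.$$

*Sources with $s\ge t-\tau_0$.* Apply (15) from time $s/2$, with Lemma 2.2 and (17). This gives $\|w(s)\|_\infty\lesssim s^{-(N+1)/2}$. So $bw+r$ contributes $\lesssim t^{-(N+1)/2-\nu}$.

For $\eta=\tau_0^{-1/2}$ and either sign,
$$hw\le C\min(1,e^{d-|z|})\le Ce^{\pm\eta z}.$$
By (11), $S(t,s)e^{\pm\eta z(s,\cdot)}\le Ce^{\pm\eta z(t,\cdot)}$ when $t-s\le\tau_0$. At both $(t,x)$ and $(t,x')$ we have $\eta|z|\ge\frac12t^{\delta/2}$. Choosing the favourable sign at each point shows that $hw$ contributes less than any negative power of $t$.

*The term at time $s_0$.* By Taylor's formula, the right side of (20) equals
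$$\nabla G_t(X)\cdot(\mathcal R\tilde X-\tilde X)+O\Big(t^{-\frac{N+1}2}+|p\cdot\tilde X|\big(|\tilde X|\,t^{-\frac{N+2}2}+s_0\,t^{-\frac{N+3}2}\big)\Big).$$
The leading term is $2(p\cdot X)(p\cdot\tilde X)G_t(X)/(\sigma^2t)$. Integrate against $w\rho$ at time $s_0$. By (17), $\bar m_1\lesssim1$ and Step 1, the error is $\lesssim t^{-(N+1)/2-1/4}$. By (17) and (19),
$$\int w\,(p\cdot\tilde X)\,\rho\;-\alpha\lesssim t^{-\nu/2}.$$
Finally, $|p\cdot X|G_t(X)/t\le Ct^{-(N+1)/2}$ and $p\cdot X=z(t,x)+O(d)$. These estimates prove (c). ∎

## 4. Critical fronts

The first lemma controls the region behind a front.

**Lemma 4.1.** *Given $c_0,\varepsilon>0$, there is $R$ with the following property. Let $0\le u\le M$ solve (1), let $y\in\mathcal H$ with $|y|\ge R$, and suppose $u(s,\cdot)\ge c_0$ on $B(y,1)$. Then $|u(t,y)-u^+(t,y)|\le\varepsilon$ for all $t\ge s+R$. If $f=f^0$, no condition on $|y|$ is needed.*

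*Proof.* Fix a continuous $0\le\eta\le1$ supported in $B(0,1)$, with $\eta(0)=1$. Apply Lemma 2.2 at the minimum point of $k$, where $v=0$. For large $n$, the linearized solution with datum $\eta(\cdot-y')$ at time $s$ is at least $cn^{-N/2}e^{n\min k}$ on $B(y',1)$ at time $s+n$. Fix $n$ for which this exceeds $4$.

By (D), there is $\varepsilon_0>0$ such that, for $\varepsilon'\le\varepsilon_0$ and large $|y'|$, the solution of (1) with datum $\varepsilon'\eta(\cdot-y')$ at time $s$ is at least $2\varepsilon'\eta(\cdot-y')$ at time $s+n$. This is uniform in $s$.

Fix $R_1$. By (P), $u(s+1,\cdot)\ge c(R_1,c_0)\,\eta(\cdot-y')$ whenever $|y'-y|\le R_1$. Iterate the doubling property and use (P) for intermediate times. We get
$$u(t,\cdot)\ge c_1\ \text{ on }B(y,R_1)\qquad\text{for all }t\ge s+C(R_1,c_0),$$
with $c_1>0$ independent of $R_1$.

By (H3), there is $\tau$ such that solutions of the periodic equation with data in $[c_1,M]$ are within $\varepsilon/2$ of $u^+$ after time $\tau$. Compare $u$ on $[t-\tau,t]$ with the solution of the periodic equation with datum $\max(u(t-\tau,\cdot),c_1)$. By (D), the two differ at $(t,y)$ by at most $\varepsilon/2$, once $R_1$ and $|y|$ are large. ∎

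In the rest of this section, $\zeta=p\cdot x-kt-\vartheta$. The next lemma shows that the values of a solution far ahead of the front determine it at the front.

**Lemma 4.2 (matching).** *Given $C_0\ge2$, the following holds for all large $L$, uniformly in $p\in\Sigma$ and $\vartheta$. Let $0\le U\le C_0$ be an entire solution of the periodic equation with $|e^\zeta U/\phi-\zeta|\le C_0$ on $\{\zeta\ge0\}$. Let $|\zeta(t_1,x_1)|\le L$, and put*
$$\mathcal B=\{t_1-L^2\log^2L\le t\le t_1,\quad|x-x_1-v(t-t_1)|\le L\log^3L\}.$$
*Suppose that, in $\mathcal B$,*
$$u_t=\mathcal Du+u\,(f^0(t,x,u)+g),\qquad|g|\le L^{-2-\delta},\qquad0\le u\le\min(C_0,L^{C_0}e^{-\zeta}),$$
*and that*
$$|e^\zeta u/\phi-\zeta|\le L^{1-\delta}\qquad\text{in }\mathcal B\cap\{L\le\zeta\le2L\}.$$
*Then $|u-U|\le L^{-\delta/2}(1+|\zeta|)e^{-\zeta}$ at $(t_1,x_1)$.*

*Proof.* Put
$$\ell=\log^2L,\quad\tau=L^2\ell,\quad t_0=t_1-\tau,\quad X=x-x_1-v(t-t_1),\quad\epsilon=L^{-2-\delta}.$$
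Let $W=e^\zeta U/\phi$ and $D=e^\zeta(u-U)/\phi$. Since $\partial_u(uf^0)\le a$,
$$D_t-\mathcal GD+(\tilde h-g)D=gW,\qquad0\le\tilde h\le C,\qquad0\le W\le C(1+\zeta_+).$$
We work in
$$\Omega=\{t_0<t\le t_1,\ \ |X|<\tfrac12L\log^3L,\ \ -\ell<\zeta<L\}.$$
We use three solutions of $w_t=\mathcal Gw$. Each is positive on $\Omega$ and on its boundary.

First, $P=\zeta+\psi+2\ell$ satisfies $P\ge1+\zeta_+$ there.

Second, take $\lambda=1+i\omega$ in (11), with $\omega=1/(2L)$. The real part of a suitable multiple is
$$\Phi_1=e^{-\sigma^2\omega^2(t-t_0)/2}\big(\cos\omega\zeta+o(1)\big),$$
because $\omega^3\tau\to0$. For $|\zeta|\le2L$ it is positive, at least $\frac12$ at time $t_0$, and at most $2e^{-c\ell}$ at time $t_1$.

Third, let $\eta$ run over the $2N$ vectors of length $\tau^{-1/2}$ along the coordinate axes. A multiple of $e_{p+\eta}$ is comparable to $e^{-\eta\cdot X}$ for $t_0\le t\le t_1$. Let $\Phi_2$ be $e^{-\ell/(2\sqrt N)}$ times the sum of these solutions. Then $\Phi_2\ge c$ where $|X|\ge\frac12L\log^3L$, and $\Phi_2(t_1,x_1)\le Ce^{-c\ell}$.

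For a large constant $C_1$, put
$$\bar D=e^{\epsilon(t-t_0)}\Big[C_1\big(L^{-\delta}+\epsilon(t-t_0)\big)P+L^{C_1}(\Phi_1+\Phi_2)\Big].$$
In $\Omega$ we have $\bar D_t-\mathcal G\bar D+(\tilde h-g)\bar D\ge C_1\epsilon P\ge|g|W$. On the boundary of $\Omega$, $|D|\le\bar D$, for the following reasons:

* Where $\zeta\ge L$, we have $|D|\le L^{1-\delta}+C_0$.
* Where $\zeta\le-\ell$, we have $|D|\le Ce^{-\ell}$.
* On the rest, $|D|\le CL^{C_0}$ and $\Phi_1+\Phi_2\ge c$.

Thus $|D|\le\bar D$ in $\Omega$. Since $\epsilon\tau=L^{-\delta}\ell$, we get $|D|\le CL^{-\delta}\ell^2(1+|\zeta|)$ at $(t_1,x_1)$. This bound is immediate if $\zeta(t_1,x_1)\le-\ell$. The lemma follows. ∎

**Proof of Proposition 1.1.** Fix $\vartheta$. Letting $L\to\infty$ in Lemma 4.2 shows that at most one bounded nonnegative entire solution satisfies (2).

For existence, let $R$ be a large constant and put $E_1=e^{-\zeta/2}\phi_{3p/2}/\phi_p$. On $\{\zeta\ge0\}$ define
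$$\overline U_\vartheta=\min\{u^+,\ \phi e^{-\zeta}(\zeta+\psi+R)\},\qquad\underline U_\vartheta=\phi e^{-\zeta}(\zeta+\psi-R+E_1)_+ .$$
On $\{\zeta<0\}$ put $\overline U_\vartheta=u^+$ and $\underline U_\vartheta=0$. For large $R$, the two definitions agree on a band adjacent to $\{\zeta=0\}$ that is wider than the jump range.

By (11) and $f^0\le a$, the function $\overline U_\vartheta$ is a supersolution. Where $\underline W=e^\zeta\underline U_\vartheta/\phi$ is positive, we have $\zeta\ge R/2$ and $\underline W\le\zeta$. There,
$$\underline W_t-\mathcal G\underline W\le-\gamma(\tfrac32)E_1\le-C\zeta^2e^{-\zeta}\le\big(f^0(t,x,\underline U_\vartheta)-a\big)\underline W .$$
So $\underline U_\vartheta$ is a subsolution. Also $\underline U_\vartheta\le\overline U_\vartheta$.

The solutions started from these two functions at time $-n$ converge monotonically, as $n\to\infty$, to entire solutions satisfying (2). By uniqueness, the two limits coincide. Call the common limit $U^\vartheta$. It is both upper and lower semicontinuous, hence continuous.

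For $0\le h\le1$ we have $\underline U_\vartheta\le\overline U_{\vartheta+h}$ and $\underline U_{\vartheta+h}\le e^h\overline U_\vartheta$. Since $f^0$ is nonincreasing, $e^h$ times a solution is a supersolution. Hence $U^\vartheta\le U^{\vartheta+h}\le e^hU^\vartheta$.

Define $U_p(\zeta;t,x)=U^{p\cdot x-kt-\zeta}(t,x)$, now with $\zeta$ as a free variable. Then (2) and (3) hold, and periodicity follows from uniqueness. The subsolution and (3) bound $U_p$ below by a positive constant on each set $\{\zeta\le C\}$. At fixed $x$, the phase $p\cdot x-kt-\vartheta$ decreases at rate $k\ge\min k>0$. So Lemma 4.1 gives $U_p\to u^+$ as $\zeta\to-\infty$. ∎

## 5. Proof of Theorem 1

Denote the observation point by $x_*=y_0+Tv$, and let $x$ be the running variable. All constants are independent of $x_*$. Enlarge $R_0$ so that $\operatorname{dist}(0,K)\le R_0$, and put
$$z=p\cdot(x-y_0)-kt,\qquad w=e^zu/\phi,\qquad d(y)=p\cdot(y_0-y),$$
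$$K'=\{y\in\mathbb R^N:\operatorname{dist}(y,K)\le R_0+1\}.$$
Then $d\ge-C$ on $K'$, and so $w(0,\cdot)\le C$.

**Step 1: decomposition.** Let $g=(f-f^0)(t,x,u(t,x))$, with positive and negative parts $g_\pm\ge0$. Choose $\varepsilon>0$ with $\varepsilon|p|\le k(p)/2$ on $\Sigma$. Let $0\le\chi_1\le1$ be a smooth cutoff, equal to $1$ for $|x|\le\varepsilon(1+t)/2$ and to $0$ for $|x|\ge\varepsilon(1+t)$. Then $w$ solves (14) with
$$h=a-f^0(t,x,u)+\chi_1g_-\ge0,\qquad b=(1-\chi_1)g,\qquad r=\chi_1g_+w .$$
By (H1), $|b|\le C\langle t\rangle^{-1-\nu}$. On the support of $\chi_1$ we have $z\le C-d(0)-kt/2$. Since $w\le Ce^z$, it follows that
$$r\le Ce^{-d(0)}e^{-c(t+|x|)}.$$
Now (15) gives $w\le C$. Hence $u\le Ce^{-z}$ and $h\le C\min(1,e^{-z})$.

Regard $h,b,r$ as given, so that (14) is linear. Let $0\le\chi\in C_c^\infty(B(0,1))$ have Lebesgue integral $1$. Integrals in $y$ below are Lebesgue integrals, also in case (L). Let $w^y$ solve (14) with datum $w(0,x)\chi(x-y)$ and with source $r\chi(y)$. Then
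$$w=\int_{K'}w^y\,dy,\qquad0\le w^y\le\|\chi\|_\infty w\le Ce^z .$$
So $e^{d(y)}w^y$ satisfies the hypotheses of Proposition 3.1, with $d=|d(y)|$ and a uniform $C_0$.

Put $\alpha(y)=\lim_{t\to\infty}\int w^yz\rho\,dx$. It vanishes outside $K'$. By Proposition 3.1(b) and (P),
$$0\le\alpha(y)\le Ce^{-d(y)/2},\qquad\alpha(y)\ge c(C_1)\int u_0(x)\chi(x-y)\,dx\quad\text{if }d(y)\le C_1.\tag{21}$$
Define
$$\beta=\frac2{\sigma^2T}\int\alpha(y)\,G_T(y_0-y)\,dy.\tag{22}$$

**Step 2: the size of $\beta$.** Put $\lambda(y)=\max\{1,\,d(y),\,|y-y_0|/\sqrt T\}$. The function $\operatorname{dist}(\cdot,K)$ is convex and vanishes at $y_0$. So, for $j\ge1$, the homothety with centre $y_0$ and ratio $1/((R_0+1)j)$ maps $K'\cap\{\lambda\le j\}$ into the cap $\mathcal C$. Therefore
$$|K'\cap\{\lambda\le j\}|\le Cj^NV.\tag{23}$$
The integrand in (22) is at most $CT^{-N/2}e^{-c\lambda(y)}$. With (23), this gives the upper bound in (5).

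For the lower bound, restrict (22) to the $(R_0+2)$-neighbourhood of $\mathcal C$. There $d\le C$ and $G_T(y_0-y)\ge cT^{-N/2}$. By (21), Fubini's theorem and (4),
$$T^{\frac{N+2}2}\beta\ \ge\ c\int_{\{\operatorname{dist}(\cdot,\mathcal C)\le R_0+1\}}u_0\ \ge\ c\int_{\mathcal C}\Big(\int_{B(y,R_0+1)}u_0\Big)dy\ \ge\ cV .$$
This proves (5). Since $c\le V\le CT^{N/2}$, we also have $|\log\beta|\le C\log T$ for large $T$.

**Step 3: convergence near the front.** Put $\zeta=z-\log\beta$ and $L=2T^{1/2-\delta}$. Now $\lesssim$ hides powers of $\log T$.

Let $|x_1-x_*|\le R+1$ and $|\zeta(t_1,x_1)|\le L$. Since $z(t,x_*)=k(T-t)$, we have $t_1=T+O(L)$. In the set $\mathcal B$ of Lemma 4.2,
$$t-T\lesssim T^{1-2\delta},\qquad|x-y_0-vt|\lesssim T^{1/2-\delta}.\tag{24}$$
In particular $\operatorname{dist}(x,K)\ge cT$ there, so $|x|\ge cT$. Hence $|g|\le CT^{-1-\nu}\le L^{-2-\delta}$ for large $T$. Also $u\le Ce^{-\zeta}/\beta\le L^Ce^{-\zeta}$.

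It remains to check the hypothesis on $\mathcal B\cap\{L\le\zeta\le2L\}$. On this set $z\ge t^{1/2-\delta}$. Proposition 3.1(a) and (24) give $w^y\le Ce^{-c\lambda(y)}$. By (23), the points with $\lambda(y)>\log^2T$ contribute less than any negative power of $T$, both to $w$ and to (22).

The remaining $y\in K'$ form a set of measure $\lesssim V$, and Proposition 3.1(c) applies to each of them. By (24),
$$t^{-1}G_t(x-y-vt)-T^{-1}G_T(y_0-y)\lesssim T^{-\frac{N+2}2-\delta}.$$
Since $\alpha(y)\le C$ and $z\le CL$, integration in $y$ gives
$$w-\beta z\lesssim VT^{-\frac{N+1}2-2\delta}.$$
By (5),
$$e^\zeta u/\phi-\zeta=w/\beta-\zeta\lesssim T^{1/2-2\delta}.$$
On the other hand, $L^{1-\delta}\ge T^{1/2-3\delta/2}$. So Lemma 4.2 applies for large $T$, and yields
$$|u-U_p(\zeta;\cdot)|\le L^{-\delta/2}(1+|\zeta|)e^{-\zeta}\qquad\text{if }|x-x_*|\le R+1,\ |\zeta|\le L.\tag{25}$$

**Step 4: all times.** Let $|x-x_*|\le R$. Where $\zeta\ge L$, both $u\le Ce^{-\zeta}/\beta$ and $U_p$ tend to $0$ uniformly as $T\to\infty$. For each fixed $R'$, (25) gives uniform convergence on $\{-R'\le\zeta\le L\}$.

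Let $s$ be the time at which $\zeta(s,x)=0$. By (25), $u(s,\cdot)\ge c_0$ on $B(x,1)$ for large $T$, with $c_0>0$ fixed. If $\zeta(t,x)\le-R'$, then $t-s\ge R'/k$. By Lemma 4.1 and Proposition 1.1, both $u$ and $U_p$ are then as close to $u^+$ as we wish, provided $R'$ and $T$ are large. This proves Theorem 1. ∎

## 6. Proofs of Theorem 2 and Corollary 3

By (3), we may replace $\beta$ in Theorem 1 by $\beta(1+o(1))$.

**Theorem 2(a).** Here $y_0=0$ and $K'$ is bounded. By Proposition 3.1(b), the integral defining $\alpha_p$ converges to $\int\alpha(y)\,dy$, with error $O(t^{-\nu/2})$ uniformly in $p\in\Sigma$. The limit is positive by (21). Since $G_T(-y)=G_T(0)(1+O(1/T))$ on $K'$, (22) gives the stated formula.

By Proposition 3.1(a), the derivative along $\Sigma$ of the integral at time $t\ge1$ is $O(t^C)$. Hence
$$|\alpha_p-\alpha_q|\le Ct^C|p-q|+Ct^{-\nu/2}.$$
Optimizing in $t$ gives Hölder continuity.

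**Theorem 2(b).** Now $p$ is a fixed positive multiple of $\xi$, $y_0\in\xi^\perp$ and $V\asymp T^{(N-1)/2}$. Thus $\beta\asymp T^{-3/2}$. The functions $z$, $w^y$ and $\alpha(y)$ do not depend on $x_*$.

For $y'\in\xi^\perp$ put $\bar\alpha(y')=\int_{\mathbb R}\alpha(y'+s\xi)\,ds$. This function is bounded, by (21). We have
$$\int_{\xi^\perp}\sqrt T\,|G_T(y'+s\xi)-G_T(y')|\,dy'\le C|s|/\sqrt T.$$
So (21) and (22) give
$$T^{3/2}\beta=\frac2{\sigma^2}\int_{\xi^\perp}\bar\alpha(y')\,\sqrt T\,G_T(y_0-y')\,dy'+O(T^{-1/2}).\tag{26}$$
On $\xi^\perp$, the kernel $\sqrt T\,G_T$ is a Gaussian of fixed total mass and width of order $\sqrt T$.

Let $\alpha^0,\bar\alpha^0,\beta^0$ be the corresponding quantities for $u^0$. Fix $t$. By (D), $u-u^0\to0$ as $|x|\to\infty$, uniformly on $[0,t]$. The coefficients of the two linear equations (14) therefore agree in this limit. So the difference between the two moments $\int w^yz\rho\,dx$ at time $t$ tends to $0$ as $|y|\to\infty$ with $d(y)$ bounded.

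These moments converge as $t\to\infty$ uniformly in such $y$, by Proposition 3.1(b). With (21), this gives $\bar\alpha-\bar\alpha^0\to0$ at infinity in $\xi^\perp$. When $N\ge2$, the kernel in (26) gives vanishing mass to each bounded set, uniformly in $y_0$. Hence $\beta/\beta^0\to1$. Theorem 1 and (3) now prove (b).

**Theorem 2(c).** For $N=1$ we have $\xi^\perp=\{0\}$, and (26) proves the claim. For $N\ge2$, part (b) lets us assume $f=f^0$.

If $n\in\Lambda$ and $|n\cdot\xi|$ is small, translation by $n$ preserves the equation and changes $u_0$ and $z$ by a uniformly small amount. Use continuous dependence up to a fixed time, and then Proposition 3.1(b) and (21), as in (b). We find that $|\bar\alpha(y')-\bar\alpha(y'')|$ is uniformly small when $y',y''\in\xi^\perp$ and $\operatorname{dist}(y'-y'',\Lambda)$ is small.

So $\bar\alpha$ is the restriction to $\xi^\perp$ of a continuous function on $\mathbb R^N/\Lambda$. It is therefore a uniform limit of trigonometric polynomials. Gaussian averages of a trigonometric polynomial converge uniformly to its constant term as the width tends to infinity. Thus (26) converges to a constant $A$, uniformly in $y_0$. By (5), $A>0$. ∎

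**Corollary 3.** Choose a smooth nonincreasing function $\omega$ with $\omega=1$ on $[0,1]$, $\omega>0$ on $[0,2)$ and $\omega<0$ on $(2,\infty)$. For large $C$,
$$au(1-Cu)\le F(t,x,u)\le au\,\omega(u)\qquad(0\le u\le1).$$
The two outer reactions have the same linearization as $F$ and satisfy (H1). They satisfy (H3), with $u^+=1/C$ and $u^+=2$ respectively, by comparison with ordinary differential equations. So Theorem 1 applies to both, with the same $t_*$.

The upper comparison gives $u(t,x)\le\varepsilon$ for $t\le t_*(x)-C_\varepsilon$. For each $R$, the lower comparison gives $u\ge1/(2C)$ on $B(x,R)$ for $t\ge t_*(x)+C_R$, when $\operatorname{dist}(x,K)$ is large.

Since $F>0$ on $(0,1)$, the solution with constant datum $1/(2C)$ exceeds $1-\varepsilon/2$ after a bounded time. Taking $R$ large and using (D) gives $u(t,x)\ge1-\varepsilon$ for $t\ge t_*(x)+C_\varepsilon$. ∎
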